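\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,mathtools,enumitem}
\usepackage[british]{babel}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HM}{\mathcal{HM}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{A short proof of the Hamiltonicity of random subgraphs of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus determined the hitting time for Hamiltonicity in the hypercube $\cQ^n$.
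For every fixed $k$, if the edges of $\cQ^n$ arrive in a random order, then with high probability the first graph of minimum degree $k$ contains $\lfloor k/2\rfloor$ Hamilton cycles and, for odd $k$, a perfect matching, all edge-disjoint.
We give a short proof of this theorem which quotes only Chernoff's bound and Hall's theorem.
The same proof strengthens their perturbation result: for all fixed $k$ and $p>0$ there is a constant $C$ such that, with high probability, $H\cup\cQ^n_p$ contains $k$ edge-disjoint Hamilton cycles for every spanning $H\subseteq\cQ^n$ with $\delta(H)\geq C$.
This answers one of their questions.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{hypercube} $\cQ^n$ has vertex set $\{0,1\}^n$, and its edges are the pairs at Hamming distance one.
It has a Hamilton cycle for every $n\geq2$.
This paper concerns the extent to which this remains true when edges are deleted at random.

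\subsection{Hamilton cycles in binomial random subgraphs of the hypercube}

Let $\cQ^n_p$ be obtained by keeping each edge of $\cQ^n$ independently with probability $p$.
Isolated vertices disappear at $p=1/2$.
Burtin~\cite{Burt77} showed that this is also the threshold for connectivity, and Bollob\'as~\cite{Bol90} showed the same for perfect matchings.
The corresponding problem for Hamilton cycles was open from the 1980s until it was solved by Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus~\cite{CEGKO}.

\begin{theorem}[\cite{CEGKO}]\label{thm:threshold}
Let $k\in\mathbb{N}$ and $p\in[0,1]$ be fixed.
If $p>1/2$, then a.a.s.~$\cQ^n_p$ has $k$ edge-disjoint Hamilton cycles.
If $p<1/2$, then a.a.s.~it has no Hamilton cycle.
\end{theorem}

They also found an almost spanning cycle in $\cQ^n_p$ for every fixed $p>0$.
Anastos, Diskin, Erde, Kang, Krivelevich and Lichev~\cite{ADEKKL} extended this to all $p$ with $pn\to\infty$, and Anastos~\cite{Ana26} recently found cycles of linear length for $p=(1+\eps)/n$.

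\subsection{Hitting time results}

In the \emph{$\cQ^n$-process}, we start with the empty graph on $\{0,1\}^n$ and insert the edges of $\cQ^n$ one by one in a uniformly random order.
The \emph{hitting time} $\tau_{\mathcal{P}}$ of an increasing property $\mathcal{P}$ is the first step at which $\mathcal{P}$ holds.
Following~\cite{CEGKO}, we write $\boldsymbol{\delta}k$ for having minimum degree at least $k$, and $\HM k$ for containing $\lfloor k/2\rfloor$ Hamilton cycles and $k-2\lfloor k/2\rfloor$ perfect matchings, no two of which share an edge.

In the analogous process on the complete graph, a Hamilton cycle a.a.s.~appears as soon as the minimum degree is $2$~\cite{AKS85,Bol84}, and Bollob\'as and Frieze~\cite{BF85} extended this to $\HM k$.
For the hypercube, Bollob\'as~\cite{Bol90} determined the hitting times for connectivity and for perfect matchings; a short proof of the former is due to Diskin and Krivelevich~\cite{DK24}.
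Our aim is to give a short proof of the main theorem of~\cite{CEGKO}.

\begin{theorem}[\cite{CEGKO}]\label{thm:hitting}
For every fixed $k\in\mathbb{N}$, the $\cQ^n$-process a.a.s.~satisfies $\tau_{\HM k}=\tau_{\boldsymbol{\delta}k}$.
\end{theorem}

The original proof occupies a memoir, and combines branching processes, the R\"odl nibble and absorption.
We are not aware of any other proof, even for $k=2$.
The proof below uses no result from~\cite{CEGKO}, and it includes the case $k=1$.

\subsection{Randomly perturbed graphs}

Bohman, Frieze and Martin~\cite{BFM03} initiated the study of Hamilton cycles in the union of a deterministic graph and a random one.
For the hypercube, it is shown in~\cite{CEGKO} that, if $\alpha,p>0$ are fixed and $H\subseteq\cQ^n$ is a given spanning subgraph with $\delta(H)\geq\alpha n$, then a.a.s.~$H\cup\cQ^n_p$ has $k$ edge-disjoint Hamilton cycles.
The authors ask whether this holds for all such $H$ simultaneously~\cite[Section~1.5]{CEGKO}.
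Our argument shows that it does, and that a constant minimum degree is enough.

\begin{theorem}\label{thm:perturbed}
For all $k\in\mathbb{N}$ and $p\in(0,1]$ there is $C\in\mathbb{N}$ such that a.a.s.~$G\sim\cQ^n_p$ has the following property: $H\cup G\in\HM k$ for every spanning $H\subseteq\cQ^n$ with $\delta(H)\geq C$.
\end{theorem}

When $p$ is close to $1/2$, one can take $C=k$.
This statement immediately implies Theorem~\ref{thm:hitting}, and we prove it together with Theorem~\ref{thm:perturbed}.

\begin{theorem}[\cite{CEGKO}]\label{thm:half}
For every $k\in\mathbb{N}$ there is $\eps>0$ such that a.a.s.~$G\sim\cQ^n_{1/2-\eps}$ has the following property: $H\cup G\in\HM k$ for every spanning $H\subseteq\cQ^n$ with $\delta(H)\geq k$.
\end{theorem}

\subsection{Organisation of the paper}

Section~\ref{sect:outline} describes the argument and the origin of its ingredients.
Sections~\ref{sect:notation} and~\ref{sect:aux} contain notation and preliminary lemmas.
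We find a path cover in Section~\ref{sect:paths} and a spanning tree in Section~\ref{sect:tree}, and combine them into a Hamilton cycle in Section~\ref{sect:cycle}.
The four theorems above are deduced in Section~\ref{sect:hitting}.

\section{Outline of the main proofs}\label{sect:outline}

\subsection{Overall outline}

We write $\cQ^n$ as the product of $\cQ^4$ and $I\coloneqq\cQ^{n-4}$, and fix a Hamilton cycle of $\cQ^4$.
Over each vertex of $I$ there is then a cycle of length $16$, its \emph{ring}, and over each edge of $I$ there are $16$ parallel edges.
A vertex or edge of $I$ is \emph{open} if its $16$ edges are all present in the random graph.
This defines a site and bond percolation on $I$ with a small constant parameter.
Apart from a few that we discard, the open vertices will be called \emph{hubs}.

Ignoring atypical vertices for the moment, the proof has three parts.
\begin{enumerate}[label=(\roman*)]
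\item We greedily partition the other vertices of $I$ into paths of open edges, so that in every neighbourhood the endpoints are much rarer than the hubs.
Each path has $16$ copies in~$\cQ^n$.
\item We join the ends of these copies in pairs, each pair through the ring of its own adjacent hub.
Hall's theorem assigns the hubs.
The result is a $2$-factor in which every cycle visits a hub, and in which every hub retains at least $15$ edges of its ring.
\item The graph of hubs is nearly regular, with edge-connectivity comparable to its degree, so it has a spanning tree of maximum degree at most $7$.
We merge the cycles along this tree, each time exchanging two parallel ring edges for the other two sides of a square.
\end{enumerate}
Since the bound $7$ does not depend on the density of hubs, rings of length $16$ suffice for every $p$.

\subsection{Exceptional vertices and edge-disjointness}

The local properties that we need fail with probability $e^{-\Omega(n)}$, which is too large for a union bound over $I$.
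However, all failures can be destroyed by deleting a set $X\subseteq V(I)$ which has only $\bigO(1)$ vertices in any ball of radius $100$.
We choose the edges of the Hamilton cycle at the vertices over $X$ in advance, greedily, from~$H$.
Near each vertex of $X$ this leaves a bounded number of loose ends, half of each parity, and we join these through short sequences of hubs.
Vertices of degree as low as $k$ are covered by the same construction.
To obtain several edge-disjoint cycles, we split the random graph into colour classes and use one set $X$ for all colours.

\subsection{Relation to earlier work}

Several ideas come from~\cite{CEGKO}: intersecting a bounded number of layers, tiling with subcubes, using a tree of bounded degree as a backbone, treating vertices in pairs of opposite parity, and showing that atypical vertices do not cluster.
So do the random splitting into colours and the derivation of Theorem~\ref{thm:hitting} from Theorem~\ref{thm:half}.
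In~\cite{CEGKO}, however, the tree and the cubes must yield an almost spanning cycle which carries an absorber for each remaining vertex.
Here the tree spans only the hubs, and the cubes serve only as a source of paths.
As a result, a one-line recursion replaces the nibble analysis, and a bound on edge-connectivity replaces the branching processes.
Absorbing cubes, skeletons and path partition theorems for the hypercube are not needed.

Part (iii) builds on the theorem of Batagelj and Pisanski~\cite{BP82} that the product of a tree $T$ and a cycle of length at least $\Delta(T)$ is Hamiltonian; see Geisler~\cite{Gei26} for its proof by merging cycles.
The fact that high edge-connectivity gives spanning trees of small degree is known~\cite{Win89,CS97}, and we prove the case we need by the exchange argument of F\"urer and Raghavachari~\cite{FR94}.
Covering most vertices by paths of large constant length, to be merged later, is also the starting point of~\cite{ADEKKL}.
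Connecting nearby vertices through many parallel translates of a path is a standard device in hypercube percolation.

\section{Notation}\label{sect:notation}

\textbf{Asymptotics}.
An event holds \emph{asymptotically almost surely} (\emph{a.a.s.}) if its probability tends to $1$ as $n\to\infty$.
We always assume that $n$ is large in terms of the fixed parameters.
Constants implicit in $\bigO(\cdot)$ depend only on these parameters.
We write $[r]\coloneqq\{1,\ldots,r\}$.

\textbf{Paths and cycles}.
A path may consist of a single vertex, and $|S|$ denotes the number of vertices of a path $S$.
In a multigraph, two parallel edges form a cycle.
A \emph{$2$-factor} is a $2$-regular multigraph with vertex set $V(\cQ^n)$.

\textbf{Hypercubes}.
Throughout, $m\coloneqq n-4$ and $I\coloneqq\cQ^m$.
Distances and balls always refer to $I$.
We identify $V(I)$ with $\mathbb{F}_2^m$, call the unit vectors \emph{directions}, and write $|x|$ for the number of ones in $x$.
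A direction is \emph{free} for $Y\subseteq V(I)$ if the corresponding coordinate is constant on $Y$.
We will use the following simple facts.
\begin{enumerate}[label=$(\mathrm{D}\arabic*)$]
\item\label{D1} If $Y$ has size and diameter $\bigO(1)$, then all but $\bigO(1)$ directions are free for $Y$.
\item\label{D2} The set $Y$ and its translates $Y+e$, with $e$ free for $Y$, are pairwise disjoint.
\item\label{D3} For $Y,Y'\subseteq V(I)$, there are at most $|Y||Y'|$ directions $e$ such that $Y+e$ meets $Y'$.
\end{enumerate}

\textbf{Fibres and rings}.
We label the vertices of $\cQ^4$ by $\mathbb{Z}_{16}$ along a Hamilton cycle, starting at the zero vector.
The vertices of $\cQ^n$ are then the pairs $(a,x)\in\mathbb{Z}_{16}\times V(I)$, and the parity of $(a,x)$ is that of $a+|x|$.
We say that $(a,x)$ lies \emph{over} $x$, and write $\pi(a,x)\coloneqq x$.
The $16$ vertices over $x$ form its \emph{fibre}, and the cycle $(0,x)(1,x)\ldots(15,x)$ is its \emph{ring}.
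An edge $xy$ of $I$ has the $16$ \emph{lifts} $(a,x)(a,y)$.
In the same way, a path in $I$ has $16$ vertex-disjoint lifts.

\textbf{Open vertices and edges}.
Given $G\subseteq\cQ^n$, a vertex of $I$ is \emph{open} if its ring lies in $G$, and \emph{closed} otherwise.
An edge of $I$ is \emph{open} if all its lifts lie in $G$.
If $G\sim\cQ^n_p$, then the vertices and edges of $I$ are open independently, each with probability $p^{16}$.

\section{Auxiliary results}\label{sect:aux}

\subsection{Basic tools}

We quote two standard results.
The first is Chernoff's bound (see e.g.~\cite[Corollary~2.3]{JLR}), and the second follows from Hall's theorem by counting edges.

\begin{lemma}\label{lem:Chernoff}
If $N$ is a binomial random variable with mean $\mu$, then $\mathbb{P}[|N-\mu|\geq\mu/3]\leq2e^{-\mu/27}$.
\end{lemma}

\begin{lemma}\label{lem:Hall}
Let $\lambda>0$.
If a bipartite graph with parts $A$ and $B$ has all degrees in $A$ at least $\lambda$ and all degrees in $B$ at most $\lambda$, then it has a matching covering $A$.
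\end{lemma}

We also need paths in $I$ which avoid a few given vertices.

\begin{lemma}\label{lem:avoid}
Let $x,y\in V(I)$ satisfy $1\leq\dist(x,y)\leq7$.
Suppose that $Y\subseteq V(I)\setminus\{x,y\}$ has at most $m/5$ vertices within distance $15$ of $x$.
Then $I-Y$ contains an $(x,y)$-path $S$ with $10\leq|S|\leq16$.
\end{lemma}

\begin{proof}
Take four coordinates in which $x$ and $y$ agree.
Starting at $x$, flip these one at a time, then flip the coordinates in which $x$ and $y$ differ, and then flip the first four back.
This gives an $(x,y)$-path with $9+\dist(x,y)$ vertices.
Disjoint sets of four coordinates give internally disjoint paths.
We thus obtain $\lfloor(m-7)/4\rfloor>m/5$ such paths, and one of them avoids $Y$.
\end{proof}

\subsection{Properties of random subgraphs of the hypercube}\label{sect:bad}

The next definition describes the local behaviour we expect of $\cQ^n_p$.

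\begin{definition}[Typical paths]\label{def:typical}
Let $G\subseteq\cQ^n$ and $q\in(0,1]$.
A path $S\subseteq I$ is \emph{short} if $1\leq|S|\leq16$.
A direction $e$ is \emph{useful} for $S$ if it is free for $V(S)$, all vertices and edges of $S+e$ are open, and the edge $\{x,x+e\}$ is open for every $x\in V(S)$.
A short path $S$ is \emph{$q$-typical} if its number of useful directions is between $\frac12q^{3|S|-1}m$ and $\frac32q^{3|S|-1}m$.
\end{definition}

In particular, a $q$-typical short path has at least $q^{47}m/2$ useful directions.
A $q$-typical vertex is joined by open edges to between $q^2m/2$ and $3q^2m/2$ open vertices.

For the rest of this section, fix $r\in\mathbb{N}$ and $p\in(0,1]$, and let
\begin{equation}\label{eq:constants}
q\coloneqq(p/r)^{16}\qquad\text{and}\qquad\gamma\coloneqq q^{47}/30.
\end{equation}
Let $G\sim\cQ^n_p$, and give each edge of $G$ a uniformly random colour from $[r]$, independently.
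The edges of colour $i$ form a graph $G_i\sim\cQ^n_{p/r}$.
We call a short path \emph{bad} if it fails to be $q$-typical for at least one of $G_1,\ldots,G_r$.

\begin{lemma}\label{lem:bad}
Fix $t\in\mathbb{N}$, and let $S_1,\ldots,S_t$ be vertex-disjoint short paths in a ball of radius $120$.
The probability that they are all bad is at most $e^{-\gamma tn}$.
If a vertex $x$ of this ball lies on none of the paths, then the same bound holds after conditioning on the set of edges of $G$ which meet the fibre of $x$.
\end{lemma}

\begin{proof}
Let $Y$ consist of the vertices of all the paths, together with $x$ if it is given.
Let $J$ be the set of directions which are free for $Y$, so $|J|=m-\bigO(1)$ by \ref{D1}.
Whether $e\in J$ is useful for $S_j$ depends only on edges of $\cQ^n$ with one endpoint over $S_j+e$ and the other over $S_j\cup(S_j+e)$.
By \ref{D2}, these sets of edges are disjoint for different pairs $(j,e)$, and they avoid the fibre of $x$.

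Hence the number $N_{ij}$ of directions in $J$ which are useful for $S_j$ in $G_i$ is binomial with mean $\mu_j\coloneqq q^{3|S_j|-1}|J|$.
Let $\cE_j$ be the event that $|N_{ij}-\mu_j|\geq\mu_j/3$ for some $i\in[r]$.
As only $\bigO(1)$ directions lie outside $J$, this event occurs whenever $S_j$ is bad.
Lemma~\ref{lem:Chernoff} gives $\mathbb{P}[\cE_j]\leq2re^{-\mu_j/27}\leq e^{-\gamma n}$.
Finally, $\cE_1,\ldots,\cE_t$ and the edges at the fibre of $x$ are mutually independent.
\end{proof}

\begin{corollary}\label{cor:bad}
A.a.s.~no ball of radius $100$ meets $\lceil1/\gamma\rceil$ vertex-disjoint bad paths.
\end{corollary}

\begin{proof}
There are at most $2^mn^{\bigO(1)}$ choices for the ball and the paths.
By Lemma~\ref{lem:bad}, for each choice the paths are all bad with probability at most $e^{-n}$.
\end{proof}

\section{Covering the closed vertices with few paths}\label{sect:paths}

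We cover most closed vertices by disjoint subcubes, and take a Hamilton path in each.
The subcubes are chosen in rounds.
Every round uses a new set of coordinates, which makes the relevant events exactly independent.

\begin{lemma}\label{lem:paths}
Fix $p,\delta\in(0,1]$ and let $G\sim\cQ^n_p$.
Then a.a.s.~the closed vertices of $I$ can be partitioned into paths of open edges in such a way that every vertex of $I$ has at most $\delta m$ neighbours which are endpoints of these paths.
\end{lemma}

\begin{proof}
Let $q\coloneqq p^{16}$ and $\eta\coloneqq8^{-2/\delta}$, and fix $\ell\in\mathbb{N}$ with $2^{1-\ell}\leq\eta/2$.
Define $\rho_0\coloneqq1-q$ and
\begin{equation}\label{eq:recursion}
\rho_i\coloneqq\rho_{i-1}-q^{\ell2^{\ell-1}}\rho_{i-1}^{2^\ell}.
\end{equation}
This sequence is non-negative and non-increasing, and \eqref{eq:recursion} forces its limit to be $0$.
Fix $s$ with $\rho_s\leq\eta/2$, and fix disjoint sets $J_1,\ldots,J_s$ of $\ell$ directions each.

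Initially, all closed vertices are \emph{active}.
In round $i\in[s]$, partition $I$ into the subcubes spanned by $J_i$.
Select each of these subcubes whose vertices are all active and whose edges are all open, and deactivate its vertices.

We claim that each vertex is active after round $i$ with probability $\rho_i$.
Whether a vertex is active after round $i-1$ depends only on which vertices and edges are open in the subcube through it spanned by $J_1\cup\dots\cup J_{i-1}$.
If $Q$ is a subcube spanned by $J_i$, then the subcubes of this kind through its $2^\ell$ vertices are disjoint, and contain none of the $\ell2^{\ell-1}$ edges of $Q$.
By induction, $Q$ is therefore selected with probability $q^{\ell2^{\ell-1}}\rho_{i-1}^{2^\ell}$, which proves the claim.

In each selected subcube, independently take a uniformly random translate of a fixed Hamilton path of $\cQ^\ell$.
Regard each vertex which is still active after round $s$ as a path by itself.
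These paths partition the closed vertices, and each vertex of $I$ is an endpoint with probability at most $\rho_s+2^{1-\ell}\leq\eta$.

Let $J\coloneqq J_1\cup\dots\cup J_s$ and $x\in V(I)$.
The neighbours $x+e$ with $e\notin J$ lie in distinct subcubes spanned by $J$, so they are endpoints independently.
The probability that at least $\delta m/2$ of them are endpoints is at most $2^m\eta^{\delta m/2}=4^{-m}$.
Since $|J|\leq\delta m/2$, a union bound over $x$ completes the proof.
\end{proof}

\section{Spanning trees of bounded degree}\label{sect:tree}

\subsection{Trees in highly edge-connected graphs}

The following lemma is a consequence of a theorem of Win~\cite{Win89}.
We include a proof along the lines of~\cite{FR94}.

\begin{lemma}\label{lem:tree}
Let $\lambda>0$, and let $\Gamma$ be a graph with $\Delta(\Gamma)\leq5\lambda$.
Suppose that at least $\lambda$ edges cross every partition of $V(\Gamma)$ into two non-empty sets.
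Then $\Gamma$ has a spanning tree $T$ with $\Delta(T)\leq7$.
\end{lemma}

\begin{proof}
Choose a spanning tree $T$ minimising the \emph{excess} $\sum_v\max\{d_T(v)-7,0\}$, and suppose that the excess is positive.
Let $Z\subseteq V(\Gamma)$ be a minimal set with the following properties.
\begin{enumerate}[label=$(\mathrm{T}\arabic*)$]
\item\label{T1} We have $d_T(v)\geq7$ for $v\in Z$, and $d_T(v)\leq7$ for $v\notin Z$.
\item\label{T2} If $D$ is the vertex set of a component of $T-Z$ and $v\in D$, then $T[D]$ can be replaced by a spanning tree of $\Gamma[D]$ so that, in the resulting spanning tree of $\Gamma$, all vertices of $D$ have degree at most $7$ and $v$ has degree at most $6$.
\end{enumerate}
Such a set exists, since $\{v:d_T(v)\geq7\}$ has both properties.
By \ref{T1}, $Z\neq\varnothing$.

Suppose that an edge $xy$ of $\Gamma$ joins two components of $T-Z$.
The $(x,y)$-path $R$ in $T$ meets $Z$; let $w$ be any vertex of $V(R)\cap Z$.
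Apply \ref{T2} to $x$ and to $y$ in their respective components, add $xy$, and delete an edge of $R$ at $w$.
This edge lies on the cycle created by $xy$, so we obtain a spanning tree $T_w$.
In $T_w$, all vertices outside $Z$ have degree at most $7$, no degree in $Z$ has increased, and the degree of $w$ has dropped by one.
By the choice of $T$, it follows that $d_T(w)=7$.

Hence $Z'\coloneqq Z\setminus V(R)$ satisfies \ref{T1}.
It also satisfies \ref{T2}.
Indeed, for $v\notin Z$ we use the same replacement as before, and for $w\in V(R)\cap Z$ we use $T_w$, which differs from $T$ only inside the component of $T-Z'$ containing $R$.
This contradicts the minimality of $Z$.

Thus $\Gamma$ has no edges between components of $T-Z$, and so each of them sends at least $\lambda$ edges of $\Gamma$ to $Z$.
The number of these components is
\[1+\sum_{v\in Z}(d_T(v)-1)-e(T[Z])\geq1+6|Z|-(|Z|-1)>5|Z|,\]
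which contradicts $\Delta(\Gamma)\leq5\lambda$.
\end{proof}

\subsection{The tree of hubs}

From here until the end of Section~\ref{sect:cycle} the argument is deterministic.
It uses only the following properties.

\begin{definition}[Good pairs]\label{def:good}
Let $G\subseteq\cQ^n$, $X\subseteq V(I)$, $q\in(0,1]$ and $K\in\mathbb{N}$.
The pair $(G,X)$ is \emph{$(q,K)$-good} if
\begin{enumerate}[label=$(\mathrm{G}\arabic*)$]
\item\label{G1} every ball of radius $100$ contains at most $K$ vertices of $X$;
\item\label{G2} every short path in $I-X$ is $q$-typical, and
\item\label{G3} the closed vertices can be partitioned into paths of open edges so that every vertex of $I$ has at most $q^2m/100$ neighbours which are endpoints.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:hubs}
Fix $q$ and $K$, and let $(G,X)$ be $(q,K)$-good.
Let $X\subseteq W\subseteq V(I)$, where $W$ has at most $33K$ vertices in every ball of radius $99$.
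Let $\Gamma$ be the graph formed by the open vertices outside $W$ and the open edges between them.
Then $\Gamma$ is non-empty and has a spanning tree $T$ with $\Delta(T)\leq7$.
\end{lemma}

\begin{proof}
Let $d\coloneqq q^2m$, and call the vertices of $\Gamma$ \emph{hubs}.
Applying \ref{G2} to single vertices, we see that $\Delta(\Gamma)\leq3d/2$ and that
\begin{equation}\label{eq:degree}
\text{every vertex of $I-X$ is joined by open edges to at least $d/2-\bigO(1)$ hubs.}
\end{equation}
By Lemma~\ref{lem:tree} with $\lambda=d/3$, it suffices to rule out a partition of $V(\Gamma)$ into non-empty sets $A$ and $B$ with fewer than $d/3$ edges of $\Gamma$ between them.
Suppose that there is one.

By \ref{G1} and \eqref{eq:degree}, every vertex of $I$ is within distance $2$ of a hub.
As $I$ is connected, there are $x\in A$ and $y\in B$ with $\dist(x,y)\leq5$.
In $\Gamma$, the vertex $x$ has at least $d/6-\bigO(1)$ neighbours in $A$, and $y$ has at least $d/6-\bigO(1)$ neighbours in $B$.
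Let $L\coloneqq\lceil2q^{-47}\rceil$, and choose distinct neighbours $x_1,\ldots,x_L\in A$ of $x$ and $y_1,\ldots,y_L\in B$ of $y$.
Applying Lemma~\ref{lem:avoid} $L$ times, we find vertex-disjoint short paths $S_1,\ldots,S_L$ in $I-X$, where $S_j$ joins $x_j$ to $y_j$.

By \ref{G2}, \ref{D1} and \ref{D3}, each $S_j$ has at least $q^{47}m/2-\bigO(1)$ useful directions $e$ such that $e$ is free for $V(S_1\cup\dots\cup S_L)$ and $S_j+e$ avoids $W$.
For each of them, $\Gamma$ contains an $(x_j,y_j)$-path with interior $S_j+e$.
By \ref{D2}, all these paths are edge-disjoint.
Each contains an edge between $A$ and $B$, so there are at least $L(q^{47}m/2-\bigO(1))\geq m-\bigO(1)>d/3$ such edges, a contradiction.
\end{proof}

\section{Hamilton cycles in good subgraphs of the hypercube}\label{sect:cycle}

A good pair $(G,X)$ gives no information about the vertices over $X$.
Their edges will be supplied separately, in the following form.

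\begin{definition}[Patches]\label{def:patch}
Let $X\subseteq V(I)$, and let $P$ be a multigraph on $V(\cQ^n)$ with $\Delta(P)\leq2$, all of whose edges are edges of $\cQ^n$.
For $x\in X$, let $W_x$ consist of $x$ and all $y\in V(I)$ such that $P$ has an edge between the fibres of $x$ and $y$.
We call $P$ an \emph{$X$-patch} if
\begin{enumerate}[label=$(\mathrm{P}\arabic*)$]
\item\label{P1} every vertex over $X$ has degree $2$ in $P$, every edge of $P$ has an endpoint over $X$, and
\item\label{P2} the sets $W_x$ with $x\in X$ are pairwise disjoint.
\end{enumerate}
\end{definition}

We allow parallel edges only in order to obtain the perfect matching when $k$ is odd.

\begin{theorem}\label{thm:cycle}
Fix $q$ and $K$, let $(G,X)$ be $(q,K)$-good, and let $P$ be an $X$-patch.
Then one can add edges of $G$ to $P$ so as to obtain a $2$-factor with exactly one cycle not contained in $P$.
In particular, if $P$ has no cycles, then it extends to a Hamilton cycle in $P\cup G$.
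\end{theorem}

\begin{proof}
Let $d\coloneqq q^2m$ and $W\coloneqq\bigcup_{x\in X}W_x$.
Each $W_x$ consists of $x$ and at most $32$ of its neighbours, so by \ref{G1} we may apply Lemma~\ref{lem:hubs}.
Let $T$ be the resulting tree.
As before, its vertices are the \emph{hubs}, and \eqref{eq:degree} holds.
Thus $V(I)$ is partitioned into $W$, the closed vertices outside $W$, and the hubs.

To \emph{traverse} a hub $z$ means to go from a vertex $(a,z)$ to one of $(a\pm1,z)$ the long way round the ring of $z$.
This visits the entire fibre of $z$ and uses $15$ edges of its ring.
Every hub will be traversed at most once.\medskip

\textbf{Step~1: Completing the degrees over $\boldsymbol{W}$.}
For each $x\in X$, make a list in which each vertex $v$ over $W_x$ occurs $2-d_P(v)$ times.
There are equally many even and odd vertices over $W_x$.
By \ref{P1} and \ref{P2}, each edge of $P$ which meets these vertices joins two of them, one of each parity.
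Hence we can split the list into $\bigO(1)$ pairs, each consisting of an even and an odd vertex.

We go through all these pairs, for all $x\in X$, one at a time.
We join each pair by a path in $G$ whose interior traverses at most $17$ previously unused hubs, all within distance $20$ of the corresponding $x$.
By \ref{G1}, at all times every ball of radius $20$ will contain only $\bigO(1)$ used hubs.

Let $(a,y),(b,y')$ be the current pair.
Then $y,y'\in W_x\setminus\{x\}$, so $y,y'\notin X$ and $\dist(y,y')\leq2$.
By \eqref{eq:degree}, there is an open edge from $y$ to an unused hub $z_1$.
Note that $z_1\neq y'$, since $y'\in W$.
Lemma~\ref{lem:avoid} gives a $(z_1,y')$-path $S$ in $I-X$ with $10\leq|S|\leq16$.
By \ref{G2} and \ref{D3}, there is a useful direction $e$ for $S$ such that $S+e$ avoids $W$ and all used hubs.
It avoids $z_1$ by \ref{D2}.
Writing $S+e=z_2\ldots z_h$, we obtain a walk
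\[y\,z_1\,z_2\ldots z_h\,y'\]
of open edges, where $z_1,\ldots,z_h$ are distinct unused hubs and $11\leq h\leq17$.

This walk has $h+1$ edges, so $h+1\equiv|y|+|y'|\pmod2$.
Since $(a,y)$ and $(b,y')$ have opposite parities, it follows that $h\equiv b-a\pmod2$.
As $h\geq8$, there is a sequence $a=a_0,a_1,\ldots,a_h=b$ in $\mathbb{Z}_{16}$ whose consecutive terms differ by $\pm1$.
For each $j\in[h]$, traverse $z_j$ from $(a_{j-1},z_j)$ to $(a_j,z_j)$.
Together with one lift of each edge of the walk, these traversals form the required path from $(a,y)$ to $(b,y')$.

Once all these paths have been added to $P$, every vertex over $W$ has degree $2$.\medskip

\textbf{Step~2: Constructing a $\boldsymbol{2}$-factor.}
Delete the vertices of $W$ from the paths in \ref{G3}.
This leaves a partition $\mathcal{R}$ of the closed vertices outside $W$ into paths of open edges.
Each deleted vertex creates at most two new endpoints, both adjacent to it.
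So every vertex of $I$ has at most $d/100+\bigO(1)$ neighbours which are endpoints of paths in $\mathcal{R}$.
Add all $16$ lifts of every path in $\mathcal{R}$.

For each endpoint $y$ and each even $a\in\mathbb{Z}_{16}$, create a \emph{request} to join $(a,y)$ to $(a+1,y)$.
If $y$ forms a path by itself, create each of its requests twice.
Consider the bipartite graph in which a request at $y$ is adjacent to an unused hub $z$ whenever $yz$ is an open edge.
By \eqref{eq:degree}, every request has degree at least $d/2-\bigO(1)\geq d/3$.
Every unused hub has degree at most $16(d/100+\bigO(1))\leq d/3$.
By Lemma~\ref{lem:Hall}, we can assign distinct hubs to the requests.

If $z$ is assigned to the request to join $(a,y)$ to $(a+1,y)$, add the edges $(a,y)(a,z)$ and $(a+1,y)(a+1,z)$, and traverse $z$ from $(a,z)$ to $(a+1,z)$.
Finally, add the ring of every hub which is still unused.
All degrees are now $2$, so we have extended $P$ by edges of $G$ to a $2$-factor $F$.
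It has the following properties.
\begin{enumerate}[label=$(\mathrm{F}\arabic*)$]
\item\label{F1} The fibre of each hub lies in a single cycle of $F$, and at least $15$ edges of its ring lie in $F$.
\item\label{F2} Every cycle of $F$ which is not contained in $P$ meets the fibre of a hub.
\end{enumerate}
Here \ref{F2} holds because every edge of $F$ which avoids the fibres of the hubs lies in $P$ or in a lift of a path in $\mathcal{R}$, and these lifts are disjoint paths which meet no edge of $P$.\medskip

\textbf{Step~3: Merging the cycles.}
Go through the edges $yz$ of $T$ in any order.
If the fibres of $y$ and $z$ lie in the same cycle of the current $2$-factor, do nothing.
Otherwise, choose $a\in\mathbb{Z}_{16}$ such that the current $2$-factor contains both ring edges
\[(a,y)(a+1,y)\qquad\text{and}\qquad(a,z)(a+1,z),\]
and replace them by $(a,y)(a,z)$ and $(a+1,y)(a+1,z)$.
The new edges lie in $G$ because $yz$ is open, and the exchange merges the two cycles into one.

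A suitable $a$ always exists.
Indeed, each of the two rings was missing at most one edge in $F$, and has since lost at most one edge for each of at most six other edges of $T$.
So at most $14$ of the $16$ values of $a$ are excluded.

No edge of $P$ is ever removed.
Since $T$ is connected, in the end the fibres of all hubs lie in one cycle.
By \ref{F2}, every other cycle is contained in $P$.
\end{proof}

\section{Hitting time result}\label{sect:hitting}

Fix $k\in\mathbb{N}$ and let $r\coloneqq\lceil k/2\rceil$.
Given $p\in(0,1]$, let $G\sim\cQ^n_p$, and define $G_1,\ldots,G_r$, $q$, $\gamma$ and bad paths as in Section~\ref{sect:bad}.
Set
\begin{equation}\label{eq:KC}
K\coloneqq16\lceil1/\gamma\rceil\qquad\text{and}\qquad C\coloneqq20kK.
\end{equation}

\subsection{Vertices with small degree}

When $p$ is close to $1/2$, vertices of degree less than $C$ are so rare that nothing else goes wrong near them.

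\begin{lemma}\label{lem:small}
Let $\eps\coloneqq(4r)^{-752}/120$ and $p\coloneqq1/2-\eps$, and let $\cU\coloneqq\{v\in V(\cQ^n):d_G(v)<C\}$.
Then a.a.s.~the following hold.
\begin{enumerate}[label=$(\mathrm{U}\arabic*)$]
\item\label{U1} For all distinct $u,v\in\cU$, we have $\dist(\pi(u),\pi(v))>200$.
\item\label{U2} For all $v\in\cU$, every bad path with a vertex within distance $2$ of $\pi(v)$ contains $\pi(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p\geq1/4$, \eqref{eq:constants} gives $\gamma\geq4\eps$.
For every vertex $v$,
\begin{equation}\label{eq:small}
\mathbb{P}[v\in\cU]\leq\binom{n}{C}(1/2+\eps)^{n-C}\leq n^{\bigO(1)}2^{-n}e^{2\eps n}.
\end{equation}
Two distinct vertices lie on at most one common edge, so in the same way both belong to $\cU$ with probability at most $n^{\bigO(1)}4^{-n}e^{4\eps n}$.
There are at most $2^nn^{\bigO(1)}$ pairs which could violate \ref{U1}, and $e^{4\eps}<2$, so \ref{U1} holds a.a.s.

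There are also at most $2^nn^{\bigO(1)}$ choices of a vertex $v$ and a short path which comes within distance $2$ of $\pi(v)$ without containing it.
By \eqref{eq:small} and the second part of Lemma~\ref{lem:bad}, \ref{U2} fails with probability at most $n^{\bigO(1)}e^{2\eps n}e^{-\gamma n}=o(1)$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:perturbed} and~\ref{thm:half}]
For Theorem~\ref{thm:half}, let $\eps$, $p$ and $\cU$ be as in Lemma~\ref{lem:small}.
For Theorem~\ref{thm:perturbed}, let $C$ be as in \eqref{eq:KC} and let $\cU\coloneqq\varnothing$.
In both cases, a.a.s.~\ref{U1}, \ref{U2} and the conclusion of Corollary~\ref{cor:bad} hold.
By Lemma~\ref{lem:paths}, a.a.s.~every $G_i$ satisfies \ref{G3} too.
Fix an outcome with all these properties.

Let $H$ be any graph as in the statement.
Replacing $H$ by $H\cup G$, we may assume that $G\subseteq H$.
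Then $\delta(H)\geq k$, and $d_H(v)\geq C$ for all $v\notin\cU$.
We must show that $H\in\HM k$.\medskip

\textbf{Step~1: Choosing the exceptional set.}
Take a maximal family of vertex-disjoint bad paths in $I-\pi(\cU)$, and let $X$ consist of their vertices together with $\pi(\cU)$.
By Corollary~\ref{cor:bad} and \ref{U1}, every ball of radius $100$ contains at most $16(\lceil1/\gamma\rceil-1)+1\leq K$ vertices of $X$.
By maximality, $I-X$ contains no bad path.
Thus $(G_i,X)$ is $(q,K)$-good for every $i\in[r]$.
Moreover, by \ref{U1} and \ref{U2},
\begin{enumerate}[label=$(\mathrm{U}\arabic*)$,start=3]
\item\label{U3} each $v\in\cU$ is the only vertex of $\cU$ in its fibre, and $\pi(v)$ is at distance at least $3$ from every other vertex of $X$.
\end{enumerate}\medskip

\textbf{Step~2: Choosing the patches.}
Let $k_i\coloneqq2$ for $i\in[r]$, except that $k_r\coloneqq1$ if $k$ is odd, so that $\sum_ik_i=k$.
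We construct edge-disjoint graphs $P_1,\ldots,P_r\subseteq H$ such that every vertex over $X$ has degree exactly $k_i$ in $P_i$.

First, for each $v\in\cU$, choose any $k$ edges of $H$ at $v$, and put $k_i$ of them into $P_i$ for each $i$.
By \ref{U3}, every other vertex receives at most one of these edges, and none of them joins the fibres of two different vertices of $X$.

Next, as long as some vertex $(a,x)$ over $X$ has degree less than $k_i$ in some $P_i$, add to $P_i$ an edge $(a,x)(a,y)$ of $H$ such that $y\notin X$ and no edge chosen so far meets the fibre of $y$.
To see that this is possible, note that $(a,x)\notin\cU$, so it has at least $C$ neighbours in $H$.
At most $4$ of them lie over $x$, and the others lie in distinct fibres.
At most $K$ of these fibres are over $X$.
A chosen edge which meets one of the remaining fibres has an endpoint over a vertex of $X$ within distance $2$ of $x$, so there are at most $16kK$ such edges.
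As $4+K+16kK<C$, a suitable edge exists.

Every chosen edge has an endpoint over $X$, and none joins the fibres of two different vertices of~$X$.
Each fibre outside $X$ receives edges from the fibre of at most one vertex of $X$.
So every $P_i$ satisfies \ref{P2}.
In $P_1\cup\dots\cup P_r$, the vertices not over $X$ have degree at most $1$, and the edges avoiding these vertices form disjoint stars centred in $\cU$.
Hence every $P_i$ with $k_i=2$ is an $X$-patch without cycles.
If $k$ is odd, then $P_r$ is a matching, and we turn it into an $X$-patch by doubling each of its edges.\medskip

\textbf{Step~3: Finding the cycles.}
For each $i\in[r]$, apply Theorem~\ref{thm:cycle} to $(G_i,X)$ and $P_i$ to obtain a $2$-factor $F_i$.
The edges of $F_i$ with an endpoint over $X$ are exactly those of $P_i$, and all its other edges lie in $G_i$.
So $F_1,\ldots,F_r$ are pairwise edge-disjoint and use only edges of $H$.
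If $k_i=2$, then $F_i$ is a Hamilton cycle.
If $k$ is odd, then $F_r$ consists of doubled edges and one cycle of $\cQ^n$.
This cycle has even length, so $F_r$ contains a perfect matching.
Therefore $H\in\HM k$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:threshold} and~\ref{thm:hitting}]
Give the edges of $\cQ^n$ independent uniform weights in $[0,1]$, and insert them in order of increasing weight.
This is the $\cQ^n$-process, and for each $p$ it passes through the graph $G(p)\sim\cQ^n_p$ of all edges of weight at most $p$.
The $2^{n-1}$ even vertices are isolated in $G(p)$ independently, each with probability $(1-p)^n$.
So for fixed $p<1/2$, a.a.s.~$G(p)$ has an isolated vertex.

Let $\eps$ be given by Theorem~\ref{thm:half}, and let $H$ be the graph at time $\tau_{\boldsymbol{\delta}k}$.
Since a.a.s.~$G(1/2-\eps)$ has an isolated vertex, a.a.s.~$G(1/2-\eps)\subseteq H$.
By Theorem~\ref{thm:half}, a.a.s.~$H\in\HM k$, that is, $\tau_{\HM k}\leq\tau_{\boldsymbol{\delta}k}$.
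The reverse inequality always holds.
This proves Theorem~\ref{thm:hitting}.

For fixed $p>1/2$, the expected number of vertices of degree less than $2k$ in $G(p)$ is at most $2^nn^{2k}(1-p)^{n-2k}=o(1)$.
Hence Theorem~\ref{thm:threshold} follows from Theorem~\ref{thm:hitting}, applied with $2k$ in place of $k$.
\end{proof}

The almost spanning cycle of~\cite{CEGKO} also follows, with an exponentially small error.

\begin{remark}
For every fixed $p\in(0,1]$ there is $c>0$ such that a.a.s.~$\cQ^n_p$ contains a cycle of length at least $(1-e^{-cn})2^n$.
\end{remark}

\begin{proof}
Run the proof of Theorem~\ref{thm:perturbed} with $k=1$ and $H=\cQ^n$.
The cycle of $F_1$ which is not a doubled edge lies in $G$ and misses at most $32|X|$ vertices.
By Lemma~\ref{lem:bad}, the expected number of bad paths is at most $2^mn^{\bigO(1)}e^{-\gamma n}$.
Each contributes at most $16$ vertices to $X$, so Markov's inequality gives the claim with $c=\gamma/2$.
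\end{proof}

\end{document}
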